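\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\frD}{\mathfrak D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\mmod}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Hom}{Hom}
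\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\title[BRST cohomologies and localization for vertex algebras]{BRST cohomologies and localization for vertex algebras associated with gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let a reductive group $G$ act on a vector space $N$, and let $\cV$ be the vertex algebra obtained by BRST reduction from the $\beta\gamma$-system on $N$ and free fermions. For a class of pairs $(G,N)$ which includes hypertoric and nonabelian quiver examples, we prove abelian and derived localization theorems for $\cV$. The BRST cohomology identifies D-modules on the loop space of the stack $N/G$ with a category of $\cV$-modules that contains every irreducible module. For superconformal QCD with group $SL_n$ or $Sp_{2n}$ it contains all modules. This proves a form of a conjecture of Costello, Creutzig and Gaiotto.
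\end{abstract}
\maketitle

\section{Introduction}

Spherical symplectic reflection algebras of wreath products and quantized hypertoric algebras are quantum Hamiltonian reductions of the ring $\frD(N)$ of differential operators on a representation $N$ of a reductive group $G$. Their modules are described geometrically by localization theorems (see \cite{KR,MN}). In \cite{Ku1}, Kuwabara used these theorems, the abelian and derived affinities, to compute the BRST cohomologies of such reductions.

The construction has a chiral version. One replaces $\frD(N)$ by the $\beta\gamma$-system on $N$, adds free fermions to cancel the anomaly, and takes the relative BRST cohomology for the affine Lie algebra. The resulting vertex algebra $\cV$ is the boundary algebra of a three-dimensional gauge theory \cite{CG}. When no fermions are needed, it is also the chiral algebra of a four-dimensional superconformal theory \cite{BL}. Hypertoric and quiver examples were studied in \cite{Ku2,AFM,AKM,CSYZ}.

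Costello, Creutzig and Gaiotto \cite{CCG} conjectured that the category of line defects of the three-dimensional theory is a derived category of $\cV$-modules. They left the choice of the modules as a part of the problem. Line defects are modelled by D-modules on the loop space of $N/G$ (see \cite{BF,HR}), so the conjecture asks for a chiral version of the affinities. Abelian gauge theories were treated by Ballin, Creutzig, Dimofte and Niu \cite{BCDN}, who work with certain tensor categories of modules. For nonabelian groups, the closest work is by Arakawa, Dai and Song \cite{ADS}. Under hypotheses similar to ours, they prove that $\cV$ is simple and construct a faithful localization functor on modules of positive energy. They deduce that strongly finitely generated modules are sums of copies of $\cV$.

We now state our results. Put $\cO=\C[[t]]$ and $\cK=\C((t))$. Let $\cD$ be the derived category of $G_\cK$-equivariant D-modules on $N_\cK$. The BRST cohomology defines a functor $\Phi$ from $\cD$ to complexes of vector spaces. For $k,l\ge0$ we construct a cyclic $\cV$-module $\PP_{k,l}$ by allowing the fields $\gamma$ and $\beta$ to have poles of order $k$ and $l$. We call a $\cV$-module \emph{moderate} if it is a quotient of a direct sum of such modules. Let $\cT$ be the category of moderate modules. Our assumptions are listed in Section~\ref{sec:prelim}. The main one is that $N$ has a closed orbit with trivial stabilizer.

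\begin{theorem}[Theorems~\ref{thm:main} and \ref{thm:filtration}]\label{intro:A}\
\begin{enumerate}
\item The category $\cD$ has a t-structure for which $\Phi$ is exact and all compact objects are bounded. The functor $\Phi$ induces equivalences
\[
\cD^\heartsuit\simeq\cT,\qquad \cD^b\simeq D^b(\cT).
\]
\item Subquotients of moderate modules are moderate, and every finitely generated $\cV$-module has a finite filtration with moderate quotients. In particular, the irreducible $\cV$-modules correspond bijectively to the simple objects of $\cD^\heartsuit$.
\end{enumerate}
\end{theorem}

No grading or energy condition is imposed on modules here. For the basic four-dimensional examples, the restriction to moderate modules also disappears.

\begin{theorem}[Theorem~\ref{thm:qcd}]\label{intro:B}
Let $G=SL_n$ and $N=(\C^n)^{\oplus 2n}$, or let $G=Sp_{2n}$ and $N=(\C^{2n})^{\oplus(2n+2)}$. Then $\cD^\heartsuit$ is equivalent to the category of all $\cV$-modules, and $\cD^b$ is equivalent to its bounded derived category.
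\end{theorem}

In general, we do not know whether an extension of two moderate modules is moderate. By Theorem~\ref{intro:A}(2), this is the only way in which $\cT$ could differ from the category of all modules.

The equivalence computes all extension groups in $\cT$. For instance, the Yoneda algebra of the vacuum module is the Coulomb branch algebra of \cite{BFN1}, as predicted in \cite{CG,CCG} (see \cite{Bu} for a formulation with factorization algebras).

The proof rests on three facts. First, the classical limit of the complex defining $\PP_{k,l}$ does not depend on $k$ and $l$. Hence the Hodge theory of Beem and Garner \cite{BG} for the vacuum gives a vanishing theorem for all these complexes. Second, the corresponding D-modules corepresent a summand of $\Phi$, by the Borel--Weil theorem for the affine Grassmannian. Third, $G_\cK$ acts freely on the loops which generically avoid a hypersurface in $N$, and the remaining loops can be neglected.

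Section~\ref{sec:reduction} contains the results on vertex algebras, and Section~\ref{sec:loop} those on D-modules. In Section~\ref{sec:affinity} we combine them and give examples.

\section{Preliminaries}\label{sec:prelim}

All vector spaces are $\Z/2\Z$-graded, and brackets are super-commutators. A module over a vertex algebra means a weak module. We write $K=G_\cO$ and $\Gr=G_\cK/K$. For a representation $E$ of $G$, set $\kappa_E(x,y)=\Tr_E(xy)$ for $x,y\in\g$.

We fix $G$ and two finite-dimensional representations $N$ and $F$ with the following properties.
\begin{enumerate}
\item[(A1)] $G$ is a product of groups $GL_n$, $SL_n$ and $Sp_{2n}$.
\item[(A2)] $\det N$ is trivial, and $N$ has a closed orbit with trivial stabilizer.
\item[(A3)] $\kappa_N=\kappa_\g+\kappa_F$.
\item[(A4)] For every cocharacter $\lambda\ne0$,
\[
\Delta(\lambda)=\tfrac12\sum_w|w(\lambda)|-\sum_{\alpha>0}|\alpha(\lambda)|>0,
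\]
where $w$ runs over the weights of $N$ and $\alpha$ over the positive roots.
\end{enumerate}
Condition (A3) is the cancellation of the anomaly, and (A4) says that the gauge theory is good.

By (A1), principal $G$-bundles are locally trivial in the Zariski topology. By (A2) and Luna's slice theorem, there are therefore a nonconstant $\delta\in\C[N]^G$ and a $G$-equivariant morphism
\[
g:N_\delta=\{\delta\neq0\}\longrightarrow G .
\]
Thus $N_\delta\simeq G\times(N_\delta/G)$. Put $\nu=\deg\delta$. Fix Hermitian forms on $N$ and $F$ invariant under a maximal compact subgroup. Let $\check\delta\in\C[N^*]^G$ be the complex conjugate of the homogeneous part of $\delta$ of degree $\nu$. Then $\check\delta(\partial)^n\delta^n$ is a positive constant for every $n$.

\section{Chiral Hamiltonian reduction}\label{sec:reduction}

\subsection{The BRST complex}

Let $\cS$ be the $\beta\gamma$-system, generated by even fields $\gamma$ and $\beta$ with values in $N$ and $N^*$. Let $\cF$ be the free fermion algebra, generated by odd fields $\psi$ and $\chi$ with values in $F$ and $F^*$. We give all these fields conformal weight $1/2$. The algebras $\cS$ and $\cF$ contain currents for $\g$ of levels $-\kappa_N$ and $\kappa_F$. Their sum $J$ has level $-\kappa_\g$. Let $b(z)=\sum b_nz^{-n-1}$ and $c(z)=\sum c_nz^{-n}$ be the ghosts, $\Lambda^{\infty/2}$ their vacuum module, and $Q$ the BRST charge.

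An $\cS$-module $M$ is \emph{integrable} if the action of $\g_\cO$ integrates to $K$. In this case the $G$-invariant vectors of $M\otimes\cF\otimes\Lambda^{\infty/2}$ which are killed by $b_0$ form a complex under $Q$. We denote its cohomology by $H^\bullet_{BRST}(M)$. For $M=\cS$ the complex is a dg vertex algebra $(C,d)$ with finite-dimensional weight spaces. We set
\[
\cV=H^0_{BRST}(\cS),\qquad \cW=(\cS\otimes\cF)^K .
\]
Elements of $\cW$ are cocycles, so there is a homomorphism $\cW\to\cV$.

\subsection{Localization}\label{sec:loc}

The fields $\delta(\gamma(z))=\sum\delta_iz^i$ and $\check\delta(\beta(z))=\sum\check\delta_iz^i$ belong to $\cW$. We write them as $\delta(z)$ and $\check\delta(z)$. The $\delta_i$ commute with each other. Moreover $\ad\delta_i$ is nilpotent on each mode of $\cS$ or $\cV$, because it lowers the number of $\beta$'s. The same holds for the $\check\delta_i$.

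Let $W$ be a module over $\cS$ or $\cV$. The vectors on which all $\delta_i$ with $i<m$ are nilpotent form a submodule $W_{\ge m}$. We put
\[
W_{[m]}=W_{\ge m}[\delta_m^{-1}].
\]
Modes act on $W_{[m]}$ by the usual formula for an Ore localization. The module axioms on a vector $\delta_m^sw$ are polynomial identities in $s$ which hold for $s\ge0$, so $W_{[m]}$ is a module. The kernel of $W_{\ge m}\to W_{[m]}$ is $W_{\ge m+1}$. We say that $W$ has \emph{order} $m$ if $W=W_{[m]}$. On such a module the geometric series defines a field $\delta(z)^{-1}$.

The localization $\cS_\delta=\cS[\delta_0^{-1}]$ is the vertex algebra of chiral differential operators on $N_\delta$. It is generated by $\cS$ and $\delta^{-1}$. Likewise $\cV_\delta=\cV[\delta_0^{-1}]=H^0_{BRST}(\cS_\delta)$ is generated by $\cV$ and $\delta^{-1}$. A module of order $m$ extends uniquely to $\cS_\delta$, respectively $\cV_\delta$ (cf.\ \cite[Section 3]{ADS}). Indeed, $\delta(z)^{-1}$ is local with respect to the given fields. In the vertex algebra generated by all of them, $\delta_0$ is bijective, so this algebra receives a homomorphism from the localization.

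\begin{lemma}\label{lem:free}
Let $M$ be an integrable $\cS$-module of order $m$. Assume that the polar coefficients of the fields $\varphi(g(\gamma(z)))$, $\varphi\in\C[G]$, are locally nilpotent on $M$. Let $M^\flat\subset M^K$ be the subspace killed by them. Then $M^\flat\ne0$ if $M\ne0$, and
\[
H^i_{BRST}(M)\simeq\begin{cases}M^\flat\otimes\cF&\text{if }i=0,\\0&\text{otherwise.}\end{cases}
\]
The isomorphism is natural in the $\widehat\g$-module $\cF$, and each class has a representative in $(M\otimes\cF)^K$.
\end{lemma}
\begin{proof}
The currents and the fields $\varphi(g(\gamma(z)))$ define an action of the algebra $\frD_G^{ch}$ of chiral differential operators on $G$. Its $K$-integrable modules are the twisted D-modules on $\Gr$ \cite{AG1}. The assumption says that $M$ is supported at the base point. By Kashiwara's lemma, $M\simeq\frD_G^{ch}\otimes M^\flat$. The $\widehat\g$-module $\frD^{ch}_G\otimes\cF$ is induced from $\C[K]\otimes\cF$. Its BRST cohomology is therefore $H^\bullet(K,\C[K]\otimes\cF)=\cF$.
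\end{proof}

For $M=\cS_\delta$ and $\cZ=\cS_\delta^\flat$ we obtain isomorphisms of vertex algebras
\begin{equation}\label{eq:split}
\cS_\delta\simeq\frD^{ch}_G\otimes\cZ,\qquad \cV_\delta\simeq\cZ\otimes\cF .
\end{equation}
The last factor is generated by $g(\gamma)^{-1}\psi$ and $g(\gamma)^{-1}\chi$. In Lemma~\ref{lem:free}, $\cV_\delta$ acts on $M^\flat\otimes\cF$ factor by factor. Every $\cF$-module is a multiple of $\cF$, so every $\cV_\delta$-module has the form $U\otimes\cF$ for a $\cZ$-module $U$.

Part (1) of the next proposition is known, see \cite{ADS} and \cite{BG}. We give a proof under our assumptions.

\begin{proposition}\label{prop:simple}\
\begin{enumerate}
\item $H^i_{BRST}(\cS)=0$ for $i\neq0$, and $\cV$ is simple.
\item The homomorphism $\cW\to\cV$ is surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
The algebra $C$ consists of the $G$-invariants in the free field algebra generated by $\beta,\gamma,\psi,\chi,b,\partial c$. Its invariant bilinear form is thus nondegenerate, and $d$ is skew-adjoint for it. So $H^\bullet(C)$ has a nondegenerate invariant form. Its weight zero part is $\C$, so it is simple. Therefore it embeds in $H^\bullet_{BRST}(\cS_\delta)=\cV_\delta$. This proves (1).

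Let $U\subset\cV$ be the orthogonal complement of the image of $\cW$. Since $\cW$ is stable under $L_0$ and $L_1$, the modes of $\cW$ preserve $U$. By Lemma~\ref{lem:free}, $\cW$ and $\delta^{-1}$ generate $\cV_\delta$. Hence $U[\delta_0^{-1}]$ is a $\cV$-submodule of $\cV_\delta$. If it is nonzero, it meets $\cV$ and so contains the vacuum. Then $\delta^n\in U$ for some $n$. This is impossible, because $\delta^n$ pairs nontrivially with $\check\delta^n\in\cW$.
\end{proof}

The following lemma adapts the idea of the faithfulness theorem of \cite{ADS} to arbitrary modules.

\begin{lemma}\label{lem:two}
Let $w$ be a vector in a $\cV$-module $W$, and let $r\in\Z$. If $\delta_i$ for $i\le r$ and $\check\delta_i$ for $i<-r$ are all nilpotent on $w$, then $w=0$. In particular, $\bigcap_mW_{\ge m}=0$.
\end{lemma}
\begin{proof}
There is a constant $e$ such that, for all $n$,
\[
\delta(z)^nw\in z^{(r+1)n-e}W[[z]],\qquad\check\delta(x)^nw\in x^{-rn-e}W[[x]].
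\]
By locality, $(x-z)^{n\nu}\check\delta(x)^n\delta(z)^nw$ lies in $x^{-rn-e}z^{(r+1)n-e}W[[x,z]]$. By Wick's theorem, its value at $x=z$ is $(\check\delta(\partial)^n\delta^n)\,w$. Hence $w\in z^{n-2e}W[[z]]$ for all $n$, and $w=0$.
\end{proof}

\subsection{Standard modules}

We grade the vector space $C$ by the number of creation operators of $\beta$ and $b$ in a monomial, and call this number the \emph{rank}. Then $d=d_0+d_1$, where $d_j$ lowers the rank by $j$. The complex $(C,d_0)$ is the associated graded complex for the rank filtration. Let $\mu$ be the moment map. On the generating series of the creation operators we have, up to signs,
\begin{equation}\label{eq:classical}
\begin{gathered}
d_0\gamma(t)=c(t)\gamma(t),\qquad d_0\beta(t)=c(t)\beta(t),\qquad d_0c(t)=\tfrac12[c(t),c(t)],\\
d_0b(t)=\mu(\gamma(t),\beta(t))+[c(t),b(t)].
\end{gathered}
\end{equation}
On $\cF$, the operator $d_0$ is the Chevalley differential of $\g_\cO$. The proof of the next lemma is the K\"ahler identity of Beem and Garner \cite{BG}.

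\begin{lemma}\label{lem:hodge}
$H^i(C,d_0)=0$ for $i\ne0$.
\end{lemma}
\begin{proof}
Use unitary bases of $N$ and $F$, and an orthonormal basis of the compact form of $\g$, with real antisymmetric structure constants $f_{ijk}$. Index the modes by weight, so that $[\beta_r,\gamma_{-r}]=[\chi_r,\psi_{-r}]=[b_n,c_{-n}]=1$. On $C$ we have
\[
d=\sum c^i_{-n}J^i_n-\tfrac12\sum f_{ijk}\,c^i_{-m}c^j_{-n}b^k_{m+n},
\]
where all mode indices are nonzero. The group $SL_2$ acts on $C$ by rotating the pairs $(b_n,nc_n)$. Its raising operator $b_n\mapsto nc_n$ commutes with $d$. This is because $f_{ijk}c^i_pc^j_qc^k_r$ is symmetric in $p,q,r$, while $p+q+r=0$. Hence $d$ generates a two-dimensional representation, and all of its elements square to zero. In particular $[d,\sigma(d)]=0$, where $\sigma(nc_n)=b_n$ and $\sigma(b_n)=-nc_n$.

Define an antilinear anti-involution by $\gamma_r^*=\beta_{-r}$, $\psi_r^*=\chi_{-r}$, $b_n^*=b_{-n}$ and $c_n^*=c_{-n}$. Then $J_n^*=-J_{-n}$ and $d^*=-d$. For an operator $x$ which changes the rank by $j$, put $x^\dagger=(-1)^j\sigma(x^*)$. We have $[x^\dagger,x]>0$ for each creation operator $x$. So $\dagger$ is the adjoint for a positive definite Hermitian form on $C$. Now $\sigma(d)=d_1^\dagger-d_0^\dagger$. Separating $[d,\sigma(d)]=0$ by rank gives
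\[
[d_0,d_0^\dagger]=[d_1,d_1^\dagger],\qquad[d_0,d_1^\dagger]=[d_1,d_0^\dagger]=0 .
\]
Thus $[d,d^\dagger]=2[d_0,d_0^\dagger]$. The two differentials have the same harmonic vectors, and Proposition~\ref{prop:simple}(1) applies.
\end{proof}

Put $A=H^0(C,d_0)$. For $k,l\geq0$, let $E_{k,l}$ be the module over all the free fields which is generated by a vector $v$, subject only to the condition that the fields
\begin{equation}\label{eq:scaled}
z^k\gamma(z),\quad z^l\beta(z),\quad z^{k+l}b(z),\quad c(z),\quad\psi(z),\quad\chi(z)
\end{equation}
are regular on $v$. Their brackets with $Q$ are again regular on $v$. Hence $d(uv)=[Q,u]v$ defines a differential on $E_{k,l}$. The group $G$ acts on $E_{k,l}$ by acting on the modes and fixing $v$. Let $C_{k,l}$ be the basic subcomplex, which consists of the $G$-invariant vectors killed by $uv\mapsto[b_0,u]v$. It is a dg module over $C$.

\begin{definition}
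Set $\PP_{k,l}=H^0(C_{k,l})$. A $\cV$-module is moderate if it is a quotient of a direct sum of modules $\PP_{k,l}$ with $k+l>0$.
\end{definition}

Following \cite[Section 3.6]{BD}, we realize $C_{k,l}$ as the fiber of a family of algebras. Regard $C[z]$ as a vertex algebra with translation operator $\nabla=\partial+\partial_z$. It acts on modules by $Y(\sum a_iz^i,z)=\sum z^iY(a_i,z)$. Consider the normally ordered monomials in the $\nabla$-derivatives of the fields \eqref{eq:scaled} in which $c$ occurs only differentiated. Let $\widetilde C_{k,l}\subset C[z]$ be the space of $G$-invariants in their $\C[z]$-span. It is a dg vertex subalgebra. By the PBW theorem, the map $a\mapsto Y(a,z)v|_{z=0}$ induces an isomorphism of complexes
\[
\widetilde C_{k,l}/z\widetilde C_{k,l}\simeq C_{k,l}.
\]
Set $\widetilde\cV_{k,l}=H^0(\widetilde C_{k,l})$.

\begin{proposition}\label{prop:standard}
We have $H^i(C_{k,l})=0$ for $i\ne0$, and the $\cV$-module $\PP_{k,l}$ is generated by $v$. Moreover $\widetilde\cV_{k,l}\subset\cV[z]$, and
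\[
\gr\widetilde\cV_{k,l}\simeq A[z],\qquad\widetilde\cV_{k,l}[z^{-1}]=\cV[z^{\pm1}],\qquad\widetilde\cV_{k,l}/z\widetilde\cV_{k,l}\simeq\PP_{k,l}.
\]
\end{proposition}
\begin{proof}
The moment map is bilinear. Hence the substitution
\[
\gamma(t)\mapsto(z+t)^k\gamma(t),\qquad\beta(t)\mapsto(z+t)^l\beta(t),\qquad b(t)\mapsto(z+t)^{k+l}b(t)
\]
commutes with \eqref{eq:classical}. It gives an isomorphism $(C,d_0)[z]\simeq\gr\widetilde C_{k,l}$. The rank filtration is exhaustive and bounded below. By Lemma~\ref{lem:hodge}, the cohomology of $\widetilde C_{k,l}$ is concentrated in degree $0$, and $\gr\widetilde\cV_{k,l}\simeq A[z]$. In particular $z$ is injective on $\widetilde\cV_{k,l}$. We also have $\widetilde C_{k,l}[z^{-1}]=C[z^{\pm1}]$. The long exact sequence for multiplication by $z$ now gives the vanishing and the last isomorphism. Finally, for $a\in\cV[z]$, the vector $Y(a,z)v|_{z=0}$ is a sum of modes of $\cV$ applied to $v$.
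\end{proof}

\section{D-modules on the loop space}\label{sec:loop}

\subsection{The BRST functor}

In this section, categories are cocomplete dg categories, and $\Hom^i(X,Y)=\Hom(X,Y[i])$. Put $N_{k,l}=t^{-k}N_\cO/t^lN_\cO$. The category $D(N_\cK)$ is the colimit of the categories $D(N_{k,l})$ of D-modules, under direct images for the embeddings and inverse images for the projections. We normalize its t-structure so that the dualizing sheaf of $N_\cO$ lies in the heart. The heart is then the category of $\cS$-modules, and this sheaf is $\cS$. The group $G_\cK$ acts strongly on $D(N_\cK)$. The action preserves the t-structure, since $\det N$ is trivial. Set
\[
\cB=D(N_\cK)^K,\qquad\cD=D(N_\cK)^{G_\cK}.
\]
The heart of $\cB$ consists of the integrable $\cS$-modules. The category $\cB$ is compactly generated, and its compact objects are bounded with finitely generated cohomology.

The representations $N$, $\g$ and $F$ define determinantal central extensions of $G_\cK$. By (A2) and (A3), their determinants are even characters, and $\pi_1(G)$ is torsion free. These extensions are therefore determined by their levels. We fix an identification of the first with the sum of the other two.

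We use the following known facts.

\begin{enumerate}
\item[(F1)] Let $G_\cK$ act strongly on a category $\mathcal C$. The forgetful functor $\mathcal C^{G_\cK}\to\mathcal C^K$ is continuous and conservative, and it has a left adjoint $\Av$. The underlying object of $\Av(M)$ is the convolution $\omega_\Gr*M$. The functor $\Av$ identifies the $G_\cK$-coinvariants of $\mathcal C$ with the invariants. See \cite[Appendix D]{Ga}.

\item[(F2)] The restriction of $\cS$-modules to $\widehat\g$ extends to a continuous $G_\cK$-equivariant functor $\Gamma:D(N_\cK)\to\widehat\g_{-\kappa_N}\mmod$. The target is the renormalized derived category. The equivariance comes from the Harish-Chandra datum formed by the currents in the completed Weyl algebra. See \cite[Section 10]{Ra} and \cite{BDFRT}.

\item[(F3)] Semi-infinite cohomology is a continuous $G_\cK$-invariant pairing between $\widehat\g_{-\kappa_N}\mmod$ and $\widehat\g_{\kappa_F}\mmod$. On $K$-equivariant complexes it induces a pairing $\langle\ ,\ \rangle_K$, which is computed by the basic subcomplex of the BRST complex. For the vacuum module $\mathbb V$ of level $\kappa_F$ we have $\langle M,\mathbb V\rangle_K=R\Gamma(K,M)$. See \cite{AG2}, \cite[Section 22]{FG} and \cite[Section 9]{Ra}.

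\item[(F4)] Let $\mathcal L$ be the line bundle of level $\kappa_F$ on $\Gr$. Then $\omega_\Gr*\mathbb V$ is the colimit of the complexes $R\Gamma(Z,\mathcal L)^*$ over closed subschemes $Z\subset\Gr$. By the Borel--Weil theorem of Kumar and Mathieu, a cofinal family of them is concentrated in degree $0$. So $L=\Av(\mathbb V)$ is an integrable representation of the extended loop group. See \cite[Chapter 8]{Kum} and \cite[Section 4.9]{BD}.
\end{enumerate}

The form $\kappa_F$ agrees with $\kappa_N$ on the center of $\g$, so it is nondegenerate there. The derived group of $G$ is simply connected. Hence the components of $\Gr$ contribute irreducible $\widehat\g$-modules with distinct central characters to $L$, and the loop group permutes them transitively. Thus $L$ is irreducible. The vacuum vector gives an embedding $L\subset\cF$, which splits because $\cF$ is unitary.

By (F1) and (F3), there is a pairing of $G_\cK$-equivariant objects which satisfies $\langle\Av M,E\rangle=\langle M,E\rangle_K$, and similarly in the second variable. For $X\in\cD$ we define
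\[
\Phi(X)=\langle\Gamma X,\cF\rangle,\qquad\Phi_0(X)=\langle\Gamma X,L\rangle=R\Gamma(K,\Gamma X).
\]
These functors are continuous, and $\Phi_0$ is a direct summand of $\Phi$. We write $\Phi^i$ and $\Phi^i_0$ for their cohomologies. For an integrable module $M$ we have
\[
\Phi^i(\Av M)=H^i_{BRST}(M).
\]
The modes of $\cW$ are $G_\cK$-invariant elements of the completed Weyl--Clifford algebra. So they are endomorphisms of the equivariant functor $\Gamma\otimes\cF$, and they act naturally on all $\Phi^i(X)$. The $\delta_i$ act through $\Gamma$ alone, so they respect the summand $\Phi_0$.

\subsection{Standard D-modules}

Let $p=k+l>0$. The group $K$ acts on $N_{k,l}$ through $K_p=G(\cO/t^p)$, whose Lie algebra we denote by $\fk_p$. Let $P_{k,l}\in\cB$ be the Chevalley complex $\frD(N_{k,l})\otimes\Lambda(\fk_p)$. It is the equivariant complex induced from the structure sheaf of $N_{k,l}/K_p$. Its zeroth cohomology is the module $\mathfrak L_0$ of \cite{Ku1} for the pair $(K_p,N_{k,l})$.

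\begin{proposition}\label{prop:corep}
We have $\Phi(\Av P_{k,l})\simeq\PP_{k,l}$. The objects $\Av P_{k,l}$ form an inverse system whose transition maps send $v$ to $v$. For all $X\in\cD$, evaluation at $v$ gives an isomorphism
\[
\varinjlim_{k,l}\Hom^i(\Av P_{k,l},X)\simeq\Phi^i_0(X).
\]
\end{proposition}
\begin{proof}
Consider the pairs of conjugate modes in which neither member kills $v\in E_{k,l}$. They generate the algebra $\frD(N_{k,l})\otimes Cl(\fk_p\oplus\fk_p^*)$, which acts on $E_{k,l}$ from the right. We have $Qv=Q_0v$, where $Q_0$ is the finite BRST element of this algebra, as in \cite[Section 6.2]{Ku1}. No constants arise from normal ordering, since $N$ and $\g$ have trivial determinant. Thus $d$ is the difference of the left action of $Q$ and the right action of $Q_0$.

Write the Clifford algebra as $\Lambda(\fk_p^*)\otimes\Lambda(\fk_p)$, the tensor product of a left and a right module. Then $E_{k,l}=\Gamma(P_{k,l})\otimes\cF\otimes\Lambda^{\infty/2}$. The right action of $Q_0$ is the Chevalley differential of $P_{k,l}$, and the right action of $b_0$ is its homotopy for the action of $\g$. Hence $C_{k,l}$ is the basic subcomplex in (F3). The first claim follows from Proposition~\ref{prop:standard}. The vector $v$ represents the image of the $K$-invariant section $1$ of $P_{k,l}$.

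For $M\in\cB$, let $M_{k,l}$ be its image under the right adjoint of $D(N_{k,l})\to D(N_\cK)$. Then $R\Hom(P_{k,l},M)=R\Gamma(K_p,\Gamma(N_{k,l},M_{k,l}))$. These complexes map to each other and to $R\Gamma(K,\Gamma M)$, which defines the transition maps. If $M$ is a finitely generated module, then for large $k$ and $l$ the spaces $\Gamma(N_{k,l},M_{k,l})$ form an exhaustive filtration of $\Gamma M$. So the colimit is $R\Gamma(K,\Gamma M)$. Both sides are continuous in $M$, and the same therefore holds for all $M$.
\end{proof}

\subsection{Strata}\label{sec:strata}

Fix generators $f_1=\delta,f_2,\dots,f_r$ of $\C[N]^G$. For $\rho\geq0$, let $\cD_\rho\subset\cD$ consist of the objects supported on
\[
\Lambda_\rho=\{x\in N_\cK\mid f_j(x)\in t^{-\rho}\cO\text{ for all }j\}.
\]
Every compact object lies in some $\cD_\rho$. The $\delta_i$ are invariant functions on $N_\cK$, so we can form the localizations $X[\delta_i^{-1}]$ in $\cD$. We have
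\begin{equation}\label{eq:localize}
\Phi^j(X[\delta_i^{-1}])=\Phi^j(X)[\delta_i^{-1}],
\end{equation}
and the same holds for $\Phi_0$. This is clear for $X=\Av M$ with $M$ a module, and such objects generate $\cD$.

For $X\in\cD_\rho$, let $X_{>n}\to X\to X_{\le n}$ be the local cohomology triangle for the closed set $\{\ord\delta>n\}$. Let $X_{[m]}=X_{>m-1}[\delta_m^{-1}]$. These objects are built from localizations by finitely many cones, since $\delta_i=0$ on $\Lambda_\rho$ for $i<-\rho$. If $\Phi(X)$ lies in degrees $\ge0$, then by \eqref{eq:localize} so does $\Phi(X_{[m]})$, and
\begin{equation}\label{eq:stratum}
\Phi^0(X_{[m]})=\Phi^0(X)_{[m]}.
\end{equation}
Again the same holds for $\Phi_0$.

\begin{lemma}\label{lem:stratum}
Let $X\in\cD_\rho$. Then $X_{[m]}=\Av M$ for an object $M\in\cB$ supported on some $t^{-k}N_\cO$, and
\[
\Phi^j(X_{[m]})=H^j(M)^\flat\otimes\cF,\qquad\Phi^j_0(X_{[m]})=H^j(M)^\flat\otimes L .
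\]
\end{lemma}
\begin{proof}
The stratum $S=\Lambda_\rho\cap\{\ord\delta=m\}$ consists of loops in $N_\delta$. So $g$ defines an equivariant map $S\to G_\cK$. If $S'$ is the preimage of $K$, then $S=G_\cK\times^KS'$. The vector $g(x)^{-1}x$ is a polynomial in the $f_j(x)$ and $\delta(x)^{-1}$, so $S'$ lies in some $t^{-k}N_\cO$. We take for $M$ the $*$-extension of the $!$-restriction of $X$ to $S'$.

The modules $H^j(M)$ satisfy the assumptions of Lemma~\ref{lem:free}. So the continuous functors $\Phi\Av$ and $\Phi_0\Av$ send the heart of $D(S')^K$ to degree $0$. The t-structure of $D(S')^K$ is right complete, and its connective part is generated by the heart under colimits. Hence both functors are t-exact, and the formulas follow.
\end{proof}

\begin{lemma}\label{lem:detect}
Let $X\in\cD_\rho$. If $\Phi_0(X)$ lies in degrees $\ge0$, then so does $\Phi(X)$.
\end{lemma}
\begin{proof}
All $\Phi_0(X_{[m]})$ lie in degrees $\ge0$. By Lemma~\ref{lem:stratum}, so do all $\Phi(X_{[m]})$. The object $X[\delta_n^{-1}]$ is a finite extension of the objects $X_{[m]}[\delta_n^{-1}]$ with $m\le n$. By \eqref{eq:localize}, every $\delta_n$ is therefore locally nilpotent on $\Phi^j(X)$ for $j<0$.

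Now $X$ is a filtered colimit of finite extensions of shifts of objects $\Av M$, with $M$ a module. Suppose that $\Phi^j(X)\ne0$. Then, as a module over the modes of $\cW$, it shares a nonzero subquotient with some $H^i_{BRST}(M)$. By Proposition~\ref{prop:simple}(2), this subquotient is a $\cV$-module. For $j<0$ this contradicts Lemma~\ref{lem:two}.
\end{proof}

\begin{proposition}\label{prop:bounded}
Let $M$ be a finitely generated integrable $\cS$-module, and let $Y=\Av M$.
\begin{enumerate}
\item The complex $\Phi(Y)$ is bounded.
\item If $X\in\cD_\rho$ and $\Phi(X)=0$, then $\Hom^\bullet(X,Y)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The module $M$ comes from some $N_{k,l}$. Enlarging $\rho$, we may assume $Y\in\cD_\rho$. The underlying object of $Y$ is filtered with quotients $\omega_\lambda*M$, where $\omega_\lambda$ is the $*$-extension of the dualizing complex of the orbit $\Gr^\lambda$. Fix $k'$ and $n$. Suppose that $x\in t^{-k'}N_\cO$, $h^{-1}x\in t^{-k}N_\cO$ and $\ord\delta(x)\le n$. Then $h=g(x)g(h^{-1}x)^{-1}$ has poles of bounded order, so it lies in one of finitely many double cosets. It follows that
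\begin{equation}\label{eq:bounded}
\text{the $!$-restriction of $Y_{\le n}$ to $t^{-k'}N_\cO$ is a bounded complex.}
\end{equation}

(1) By \eqref{eq:bounded} and the proof of Lemma~\ref{lem:stratum}, each $\Phi(Y_{[m]})$ is bounded. Hence, for large $|j|$, all $\delta_i$ with $i\le l\nu$ are locally nilpotent on $H^j_{BRST}(M)$. The $\check\delta_i$ with $i<-l\nu$ are already locally nilpotent on $M$. So $H^j_{BRST}(M)=0$ by Lemma~\ref{lem:two}.

(2) Write $X_{[m]}=\Av M'$ as in Lemma~\ref{lem:stratum}. All cohomology modules of $M'$ vanish, so $M'\in\cB^{\le-s}$ for every $s$. By \eqref{eq:bounded}, $\Hom^\bullet(X_{[m]},Y_{\le n})=0$. Since also $\Hom^\bullet(X_{>n},Y_{\le n})=0$, we obtain $\Hom^\bullet(X,Y_{\le n})=0$. It remains to prove $\varprojlim Y_{>n}=0$.

Let $P\in\cB$ be compact, coming from $N_{k',l'}$. It suffices to show that, for fixed $j$, the group $\Hom^j(P,Y_{>n})$ vanishes for large $n$. The contribution of $\Gr^\lambda$ to it is
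\begin{equation}\label{eq:contribution}
\Hom^{j+2\dim\Gr^\lambda}(P,\,t^\lambda M_{>n}),
\end{equation}
taken equivariantly for $K\cap t^\lambda Kt^{-\lambda}$. A lower bound on the degrees can be checked without the equivariance.

We first give a bound which is uniform in $n$. Use the coordinates on $N_\cK$ defined by a weight basis of $N$. Put $e=\frac12\sum_w|w(\lambda)|$. Since $\det N$ is trivial, the positive $w(\lambda)$ sum to $e$ and the negative ones to $-e$. Below, $O(1)$ is independent of $\lambda$ and $n$. There are $e-O(1)$ coordinates which vanish on $t^{-k'}N_\cO$ and along which $t^\lambda M$ is constant. Hence the local cohomology of $t^\lambda M$ along $t^{-k'}N_\cO$ lies in degrees $\ge e-O(1)$. The same is then true for $t^\lambda M_{>n}$, since local cohomology is left exact. There are $e-O(1)$ further coordinates which vanish on the support of this complex and along which $P$ is constant. On the affine line, $R\Hom$ from the structure sheaf to the delta module is concentrated in degree $1$. So \eqref{eq:contribution} vanishes unless
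\[
j\ge2e-2\dim\Gr^\lambda-O(1)=2\Delta(\lambda)-O(1).
\]
By (A4), this leaves finitely many $\lambda$.

To treat these, choose $y\in N$ at which the top homogeneous part of $\delta$ does not vanish. For $x\in N_\cK$, the polynomial $\delta(x+uy)$ in $u$ has degree $\nu$ and constant leading coefficient. Factoring it, we see that the condition $\ord\delta(x+uy)>n$ confines $u\in\cK$ to at most $\nu$ cosets of $t^{\lceil n/\nu\rceil}\cO$. Hence $\{\ord\delta>n\}$ has codimension at least $n/\nu-l$ in each coset of $t^lN_\cO$. The module $M$ is constant along these cosets. So $M_{>n}$ lies in degrees $\ge n/\nu-l$, and \eqref{eq:contribution} vanishes for large $n$.
\end{proof}

\section{Chiral affinities}\label{sec:affinity}

\subsection{Objects with bounded support}

Let $\cD_\rho^{\le0}$ consist of the objects $X\in\cD_\rho$ for which $\Phi(X)$ lies in degrees $\le0$. This subcategory is presentable and is closed under colimits and extensions. It therefore defines a t-structure on $\cD_\rho$ \cite[Proposition 1.4.4.11]{Lu}. (Perverse t-structures on quotients of loop spaces appear in \cite{BKV}.)

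We need a version of Proposition~\ref{prop:corep} inside $\cD_\rho$.
\begin{enumerate}
\item[($*$)] Let $X\in\cD_\rho$ and $w\in\Phi^0_0(X)$. There are morphisms $\Av P_{k,l}\to Y_w\to X$ which send $v$ to $w$, such that $Y_w\in\cD_\rho^{\le0}$ and $\PP_{k,l}\to\Phi^0(Y_w)$ is surjective.
\end{enumerate}
To prove this, represent $w$ by a morphism $P_{k,l}\to X$. Increase $l$ until $\Lambda_\rho\cap t^{-k}N_\cO$ is defined by finitely many $K$-invariant polynomials $h_i$ on $N_{k,l}$. The morphism is an equivariant section of a complex supported on their zero set. Hence it extends to the Koszul complex of sufficiently high powers of the $h_i$. Let $Y_w$ be obtained from this Koszul complex by induction and $\Av$. It is a finite complex of copies of $\Av P_{k,l}$ in degrees $\le0$, with one copy in degree $0$. This proves ($*$).

\begin{proposition}\label{prop:local}
The functor $\Phi$ is t-exact on $\cD_\rho$. If $X\in\cD_\rho^\heartsuit$, then $\Phi(X)$ is a moderate $\cV$-module, and every submodule $W\subset\Phi(X)$ is generated by $W\cap\Phi_0(X)$.
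\end{proposition}
\begin{proof}
Right exactness holds by definition. If $X\in\cD_\rho^{\ge0}$, then $\Phi_0(X)$ lies in degrees $\ge0$ by ($*$). Lemma~\ref{lem:detect} now gives left exactness.

Let $X$ lie in the heart, and let $W\subset\Phi(X)$ be stable under the modes of $\cW$. Let $X'\subset X$ be the image of $H^0(\bigoplus Y_w)$, where $w$ runs over $W\cap\Phi_0(X)$. By Propositions~\ref{prop:simple}(2) and \ref{prop:standard}, $\Phi(X')$ is generated by $W\cap\Phi_0(X)$ and is a moderate $\cV$-module. For $W=\Phi(X)$ we have $\Phi_0(X/X')=0$. Hence $\Phi(X/X')=0$ by Lemma~\ref{lem:detect}, and $\Phi(X)$ is moderate.

For general $W$, we replace $X$ by $X/X'$ and $W$ by $W/\Phi(X')$. Then $W\cap\Phi_0(X)=0$, and we must prove $W=0$. If not, then $W_{[m]}\ne0$ for some $m$ by Lemma~\ref{lem:two}. By \eqref{eq:stratum} and Lemma~\ref{lem:stratum}, $W_{[m]}$ is a $\cV_\delta$-submodule of $H^0(M)^\flat\otimes\cF$. It has the form $U\otimes\cF$, so it meets $H^0(M)^\flat\otimes L=\Phi_0(X)_{[m]}$ nontrivially. The operation $W\mapsto W_{[m]}$ preserves intersections. Hence $W\cap\Phi_0(X)\ne0$, which is a contradiction.
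\end{proof}

\subsection{Abelian and derived affinities}

We give $\cD$ the t-structure whose connective part is generated by all the $\cD_\rho^{\le0}$. Let $X_\rho$ be the local cohomology of $X\in\cD$ along $\Lambda_\rho$. Then $X=\varinjlim X_\rho$, and $X\in\cD^{\ge0}$ if and only if $X_\rho\in\cD_\rho^{\ge0}$ for all $\rho$.

\begin{theorem}\label{thm:main}\
\begin{enumerate}
\item The functor $\Phi$ is t-exact. If $M$ is a finitely generated integrable $\cS$-module, then $\Av M$ is bounded. In particular, all compact objects are bounded. The object $\Av\cS$ lies in the heart.
\item The functor $\Phi:\cD^\heartsuit\to\cT$ is an equivalence. The category $\cT$ is closed under subquotients and contains $H^i_{BRST}(M)$ for every integrable $\cS$-module $M$.
\item The inverse equivalence extends to an equivalence $D^b(\cT)\simeq\cD^b$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Exactness follows from Proposition~\ref{prop:local} and the continuity of $\Phi$. Let $Y=\Av M$. By Proposition~\ref{prop:bounded}(1), $\Phi(Y)$ lies in some interval $[a,b]$ of degrees. For large $\rho$ we then have $Y\in\cD_\rho^{\le b}$. The truncation $\tau^{<a}Y$ in $\cD_\rho$ is killed by $\Phi$. By Proposition~\ref{prop:bounded}(2), the map $\tau^{<a}Y\to Y$ is zero, so $\tau^{<a}Y=0$. Thus $Y\in\cD^{[a,b]}$. For $M=\cS$ we can take $a=b=0$.

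(2) Let $X\in\cD^\heartsuit$. We first show that $\Phi(X)=0$ implies $X=0$. By Proposition~\ref{prop:corep}, any morphism $\Av P_{k,l}\to X$ is killed by a transition map. Transition maps are surjective on $\Phi^0$, so their cones lie in $\cD^{\le-1}$. Hence the morphism is itself zero. Now apply ($*$) to $w\in\Phi^0_0(X_\rho)$. The cone of $\Av P_{k,l}\to Y_w$ also lies in $\cD^{\le-1}$. Therefore $\Hom(Y_w,X_\rho)=\Hom(Y_w,X)=0$, and $w=0$. By Lemma~\ref{lem:detect}, the object $H^0(X_\rho)\in\cD_\rho^\heartsuit$ is killed by $\Phi$. It then lies in $\cD_\rho^{\le-1}$, so it is zero. This holds for all $\rho$, whence $X\in\cD^{\ge1}$ and $X=0$. Thus $\Phi$ is faithful on the heart.

For any $X\in\cD^\heartsuit$ we have $\Phi(X)=\varinjlim\Phi(H^0X_\rho)$. By Proposition~\ref{prop:local}, this is a moderate $\cV$-module. Let $W$ be a submodule. Applying the same proposition to the preimages of $W$, we see that $W$ is generated by $W\cap\Phi_0(X)$. Represent these generators by morphisms $\Av P_{k,l}\to X$, and let $X'$ be the image of $H^0$ of their direct sum. Then $W=\Phi(X')$.

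So every submodule comes from a subobject. Apply this to the graph of a homomorphism $\Phi(X)\to\Phi(Y)$. We obtain a subobject of $X\oplus Y$ which projects isomorphically onto $X$. Hence $\Phi$ is full. Its essential image contains the $\PP_{k,l}$ and is closed under direct sums and subquotients. So it equals $\cT$. It contains $H^i_{BRST}(M)=\Phi(H^i\Av M)$.

(3) By \cite[Proposition 3.1.16]{BBD}, it suffices to prove the following. If $X,Y\in\cD^\heartsuit$ and $i>0$, then each $\alpha\in\Hom^i(X,Y)$ is killed by an epimorphism onto $X$ in the heart.

We have $\Phi^i_0(Y)=0$. By Proposition~\ref{prop:corep}, each $w\in\Phi_0(X)$ is therefore represented by a morphism $\Av P_{k,l}\to X$ which kills $\alpha$. Let $P$ be the direct sum of their sources. By (2), $H^0(P)\to X$ is an epimorphism. The complex $\Phi(P)$ is concentrated in degree $0$, so all cohomology objects of $\tau^{<0}P$ vanish. Hence $\tau^{<0}P\in\cD^{\le-s}$ for every $s$, and $\Hom^i(H^0P,Y)=\Hom^i(P,Y)$. So this epimorphism kills $\alpha$.
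\end{proof}

\begin{theorem}\label{thm:filtration}
Every finitely generated $\cV$-module has a finite filtration with moderate quotients. In particular, every irreducible $\cV$-module is moderate.
\end{theorem}
\begin{proof}
Let $W$ be finitely generated. Choose $r$ such that $\delta_i$ and $\check\delta_i$ kill the generators for $i<-r$. These modes are then locally nilpotent on $W$. Hence $W_{\ge-r}=W$, and $W_{\ge r+1}=0$ by Lemma~\ref{lem:two}. The quotient $W_{\ge m}/W_{\ge m+1}$ embeds in the $\cV_\delta$-module $W_{[m]}=U\otimes\cF$. By \eqref{eq:split} and Lemma~\ref{lem:free}, this module is $H^0_{BRST}(\frD_G^{ch}\otimes U)$. Now apply Theorem~\ref{thm:main}(2).
\end{proof}

Put $\mathcal R=\{(hK,x)\in\Gr\times N_\cO\mid x\in hN_\cO\}$. By adjunction and base change, $\Hom^\bullet(\Av\cS,\Av\cS)$ is the equivariant Borel--Moore homology $H^K_{-\bullet}(\mathcal R)$, and composition is the convolution product (see \cite{BDFRT}). This is the Coulomb branch algebra $\C[\mathcal M_C(G,N)]$ of \cite{BFN1}. So Theorem~\ref{thm:main} has the following special case.

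\begin{corollary}\label{cor:coulomb}
There is an isomorphism of graded algebras $\Ext^\bullet_{\cT}(\cV,\cV)\simeq\C[\mathcal M_C(G,N)]$.
\end{corollary}

\subsection{Superconformal QCD}

In this subsection $F=0$. We take either $G=SL(U)$ with $U=\C^n$ and $N=U^{\oplus2n}$, or $G=Sp(U)$ with $U=\C^{2n}$ and $N=U^{\oplus(2n+2)}$. The orbit of a tuple of vectors spanning $U$ is closed and free, and the rest of (A1)--(A4) is immediate. Since $F=0$, the algebra $A$ is a commutative differential algebra.

\begin{lemma}\label{lem:flat}
The Taylor coefficients of $\mu(\gamma(t),\beta(t))$ form a regular sequence.
\end{lemma}
\begin{proof}
Work modulo $t^p$. Over $x\in N_{0,p}$, the fiber of $\mu^{-1}(0)$ has dimension $\dim N_{0,p}-\dim\fk_p+\dim(\fk_p)_x$. So it suffices to show that $\{(\xi,x)\in\fk_p\times N_{0,p}\mid\xi x=0\}$ has dimension at most $\dim N_{0,p}$.

Consider the $\xi$ whose image in $U\otimes\cO/t^p$ has dimension $r$. For $SL(U)$ they lie in finitely many orbits under left and right multiplication by invertible matrices. The tangent spaces $\{a\xi+\xi a'\}$ have dimension at most $2r\dim U$. For $Sp(U)$ we regard $\xi$ as a symmetric form. There are finitely many congruence classes, and the tangent spaces $\{a\xi+\xi a^t\}$ have dimension at most $r\dim U$. In both cases this is at most the rank of $\xi$ on $N_{0,p}$, as required.
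\end{proof}

\begin{proposition}\label{prop:fg}
The differential algebra $A$ is finitely generated.
\end{proposition}
\begin{proof}
Give $\beta$ and $\gamma$ degree $1$, $b$ degree $2$ and $c$ degree $0$. Then $A=\bigoplus A_s$. Let $I_s$ be the part of degree $s$ of $A_+/A_+^2$. We show that $I_s$ is finitely generated over $\C[\partial]$, and that it vanishes for large $s$. All duals below are graded duals.

Put $T=N\oplus N^*$. The dual of the part of degree $s$ of the Koszul complex is a complex $\cE_s$ of $\g[t]$-modules, with
\[
\cE_s^p=S^{s-2p}(T[t])\otimes\Lambda^p(\g[t]).
\]
An element of $\cE_s^p$ is a polynomial in $s-p$ variables with values in $T^{\otimes(s-2p)}\otimes\g^{\otimes p}$. Count each variable of $\g[t]$ twice. This makes $\cE_s^p$ a finite Cohen--Macaulay module of dimension $s-p$ over $R_s=\C[x_1,\dots,x_s]^{\mathfrak S_s}$. The differential sets two variables equal and applies $\mu$, so it is $R_s$-linear. By Lemma~\ref{lem:flat},
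\[
A_s^*=H^0(\cE_s)/\g[t]H^0(\cE_s).
\]
By Lemma~\ref{lem:hodge}, this is the only cohomology of the relative chain complex $C_\bullet(\g[t],\g;\cE_s)$.

The submodule $I_s^*\subset A_s^*$ is the joint kernel of the coproducts $A_s^*\to A_{s'}^*\otimes A_{s''}^*$ with $s',s''>0$. We claim that it is supported on the line $D=\{x_1=\dots=x_s\}$. At a point outside $D$, divide the coordinates into two nonempty groups with disjoint sets of values, of sizes $s'$ and $s''$. After completion at this point, $\cE_s$ is the completed tensor product of $\cE_{s'}$ and $\cE_{s''}$. By the Chinese remainder theorem, $\g[t]$ acts on the two factors independently modulo any power of the maximal ideal. So the coproduct is an isomorphism on these completions, which proves the claim.

The function $q=\sum x_i$ acts on $A$ as a locally nilpotent derivation, and $[q,\partial]=\pm s$ on $A_s$. Hence $I_s=\C[\partial]\otimes\ker q$. Here $\ker q$ is dual to $I_s^*/qI_s^*$, which is finite-dimensional by the claim.

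Next, the local cohomology $R\Gamma_D(\cE_s^p)$ is concentrated in degree $s-p-1$. So $R\Gamma_D(\cE_s)$ is concentrated in degree $s-1$, and
\[
I_s^*\subset H^0_D(A_s^*)=H_{s-1}\bigl(\g[t],\g;H_D^{s-1}(\cE_s)\bigr).
\]
The coefficient module is filtered by the $H_D^{s-p-1}(\cE^p_s)$. Each of these is a summand of a module with an exhaustive filtration by copies of $T^{\otimes(s-2p)}\otimes\g^{\otimes p}\otimes\C[x]$, on which $\g[t]$ acts by evaluation at $x$. We can remove $x$ by translating $t$.

By the theorem of Garland and Lepowsky \cite{GL}, $H_i(t\g[t])$ is a sum of irreducible $\g$-modules with extremal weights $\pm\, w\cdot0$. Here $w$ runs over certain elements of length $i$ in the affine Weyl group, and $w\cdot0$ is the finite part of the dot action at level zero. Let $\|\ \|$ be the norm whose unit ball is the convex hull of the weights of $T$. Roots have norm at most $2$. So $I_s\ne0$ implies that, for some $w$,
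\[
\|w\cdot0\|\le s=\ell(w)+1 .
\]
Let $\lambda$ be the translation part of $w$. Up to bounded errors, $w\cdot0=\pm\frac12\kappa_\g(\lambda,\cdot)$ and $\ell(w)=\sum_{\alpha>0}|\alpha(\lambda)|$. Put $|\lambda|=\min_a\sum|\lambda_i-a|$ for $SL_n$, and $|\lambda|=\sum|\lambda_i|$ for $Sp_{2n}$. Then
\[
\begin{array}{lll}
SL_n:&\|\tfrac12\kappa_\g(\lambda,\cdot)\|=n|\lambda|,&\sum_{\alpha>0}|\alpha(\lambda)|\le(n-1)|\lambda|,\\[2pt]
Sp_{2n}:&\|\tfrac12\kappa_\g(\lambda,\cdot)\|=(2n+2)|\lambda|,&\sum_{\alpha>0}|\alpha(\lambda)|\le2n|\lambda|.
\end{array}
\]
Thus only finitely many $w$, and so only finitely many $s$, can occur.
\end{proof}

\begin{theorem}\label{thm:qcd}
For these pairs $(G,N)$, every $\cV$-module is moderate.
\end{theorem}
\begin{proof}
Choose homogeneous generators $a_i\in A_+$, and let $h$ bound their conformal weights. For $k>0$, we lift them to elements $\tilde a_i\in\widetilde\cV_{k,k}$ by Proposition~\ref{prop:standard}. Together with $z$, the lifts generate the vertex algebra $\widetilde\cV_{k,k}$.

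The proof of that proposition also applies to the subcomplex $\widetilde C_{k,k}\cap C_{\le h}[z]$, where the subscript refers to conformal weight. So we can choose $\tilde a_i\in\cV_{\le h}[z]$. We can also choose $\tilde a_i$ homogeneous, with $z$ of weight $-1$. Its weight is then at most $h-k$. Hence $\tilde a_i\in z^{\lceil k-h\rceil}\cV_{\le h}[z]$.

Let $w$ be a vector in a $\cV$-module $W$. Since $\cV_{\le h}$ is finite-dimensional, all $Y(\tilde a_i,z)w$ are regular when $k$ is large. The elements acting regularly on a given vector form a vertex subalgebra. So all of $\widetilde\cV_{k,k}$ acts regularly on the vector $u=(v,w)\in\PP_{k,k}\oplus W$.

The submodule generated by $u$ is spanned by the coefficients of $Y(a,z)u$ for $a\in\cV$ \cite[Proposition 4.5.6]{LL}. We have $\widetilde\cV_{k,k}[z^{-1}]=\cV[z^{\pm1}]$, and $\widetilde\cV_{k,k}$ is stable under $\nabla$. So this submodule is the image of $\widetilde\cV_{k,k}/z\widetilde\cV_{k,k}$ under $a\mapsto Y(a,z)u|_{z=0}$. By Proposition~\ref{prop:standard}, it projects isomorphically onto $\PP_{k,k}$. It is therefore the graph of a homomorphism $\PP_{k,k}\to W$ which sends $v$ to $w$.
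\end{proof}

\subsection{Examples}

\subsubsection{Hypertoric varieties}
Let $G$ be a torus, and let $N$ be a faithful representation whose weights sum to zero. The assumptions hold with $F=N$. The algebra $\cV$ is the fermionic version \cite{AFM} of Kuwabara's hypertoric vertex algebra \cite{Ku2}.

\subsubsection{Quiver varieties}
Put $N_f=\Hom(\C^f,\C^n)\oplus\Hom(\C^n,\C^f)$. For $G=GL_n$ and $N=N_f$ with $f\ge n$, the assumptions hold with $F=(\C^n)^{\oplus(2f-2n)}\oplus\det^{\oplus2}$. The corresponding quiver variety is the cotangent bundle of a Grassmannian.

Next let $G=\prod_{i\in\Z/\ell}GL_n$. Let $N$ be the representation space of the oriented cyclic quiver, together with $N_f$ at one vertex, where $f\geq1$. The assumptions hold with
\[
F=(\C^n)^{\oplus2f}\oplus\bigoplus_i({\det}_i\otimes{\det}_{i+1}^{-1}).
\]
For $\ell=1$, Corollary~\ref{cor:coulomb} and \cite{BFN2} give
\[
\Ext^\bullet_\cT(\cV,\cV)\simeq\C[\C^{2n}]^{G(2f,1,n)},
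\]
which is the classical limit of a spherical symplectic reflection algebra. The Calogero--Moser quiver of \cite{Ku1,AKM} has a single framing arrow. It does not satisfy (A2) and is not covered by our results.

\subsubsection{Simple affine vertex algebras}
For $G=Sp_{2n}$ in Theorem~\ref{thm:qcd}, the algebra $\cV$ is the simple affine vertex algebra $L_{-2n}(\mathfrak{so}_{4n+4})$ \cite{ADS}. So the bounded derived category of all its modules is $\cD^b$. Take $n=1$. The Coulomb branch is then the Kleinian singularity of type $D_4$ \cite{BFN1}. In the category of all $L_{-2}(\mathfrak{so}_8)$-modules we obtain
\[
\Ext^\bullet(\cV,\cV)\simeq\C[x,y,z]/(x^2+y^2z+z^3),\qquad\deg x=6,\quad\deg y=\deg z=4 .
\]

\end{document}
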